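\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\com}{\mathbb{C}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\hodge}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\rarr}{\rightarrow}
\newcommand{\sym}{\operatorname{Sym}}

\begin{document}
\title{Hodge classes and vanishing on the boundary of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\pagestyle{plain}
\setcounter{section}{-1}
\section{\bf{Introduction}}

\subsection{Overview}
Let $\Mb_{g,n}$ be the moduli stack of stable pointed curves over $\com$, and let $\lambda_i$ be the Chern classes of the Hodge bundle $\hodge$. The classes $\lambda_g$ and $\lambda_g\lambda_{g-1}$ owe their role in intersection theory to their vanishing on parts of the boundary. Conjectures of Hain--Looijenga and Faber--Pandharipande predict, in particular, that each is the unique tautological class of lowest degree with its vanishing property.

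We study these two predictions in rational cohomology. The prediction for $\lambda_g$ is proven for all $g$ and $n$, and among all cohomology classes, tautological or not. The prediction for $\lambda_g\lambda_{g-1}$ is shown to be false on $\Mb_g$ for every even $g\geq 12$. The statements are in Section \ref{results}.

\subsection{Two ideals}
A class is said to {\em vanish on} a boundary divisor if its pull-back under the corresponding gluing map is zero. The complement of the locus $M^c_{g,n}$ of curves of compact type is the image of
$$\iota:\Mb_{g-1,n+2}\rarr \Mb_{g,n}.$$
We have $\iota^*\lambda_g=0$, and $\lambda_g\lambda_{g-1}$ vanishes on every boundary divisor of $\Mb_g$. Integration against the two classes therefore defines evaluations on $M^c_{g,n}$ and on $M_g$. See [FP1] for these facts and for the definition of the tautological rings.

Faber and Pandharipande [FP2] conjectured that every tautological class killed by $\iota^*$ is a multiple of $\lambda_g$, and that every tautological class vanishing on the whole boundary of $\Mb_g$ is a multiple of $\lambda_g\lambda_{g-1}$. The second statement goes back to Hain and Looijenga [HL]. In the lowest degrees, the conjectures read:
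\begin{enumerate}
\item[(A)] The tautological classes of codimension at most $g$ on $\Mb_{g,n}$ which are killed by $\iota^*$ are the scalar multiples of $\lambda_g$.
\item[(B)] The tautological classes of codimension at most $2g-1$ on $\Mb_g$ which vanish on the boundary are the scalar multiples of $\lambda_g\lambda_{g-1}$.
\end{enumerate}

\subsection{Earlier work}
Faber [F] related the full conjectures to the Gorenstein conjectures for the tautological rings. The latter are now known to fail [PT], [P2], [Ca], [CLS], [Pi]. For example, Pixton [Pi] has found by computer a tautological class of codimension $60$ on $\Mb_{25}$ which vanishes on the boundary and is not a tautological multiple of $\lambda_{25}\lambda_{24}$. This class lies above the range of (B).

The injectivity of $\iota^*$ in low degree was studied by Arbarello and Cornalba [AC]. Their induction reduces such questions to the compactly supported cohomology of $M_{g,n}$. By Harer's bound [Har] and its improvement in [CFP], [MSS],
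$$H^k_c(M_{g,n})=0 \quad\text{for } k<2g,$$
see [BFP]. It follows that $\iota^*$ is injective below the cohomological degree $2g$ of $\lambda_g$. The method stops exactly there. The group $H^{2g}_c(M_g)$ is dual to $H^{4g-6}(M_g)$, whose dimension grows at least exponentially in $g$ by the theorem of Chan, Galatius, and Payne [CGP].

\subsection{Results}\label{results}
Cohomology is taken with $\Q$-coefficients unless others are specified.

\begin{thm}\label{one}
Let $g\geq 1$ and $2g-2+n>0$. The kernel of
$$\iota^*:H^{2g}(\Mb_{g,n})\rarr H^{2g}(\Mb_{g-1,n+2})$$
is the line spanned by $\lambda_g$.
\end{thm}

The tautological classes of dimension $g$ on $M^c_{g,n}$ are known to span a line [GV], [FP2]. Theorem \ref{one} extends this, in cohomology, to arbitrary cycles.

\begin{cor}\label{socle}
The image of $H^{4g-6+2n}(\Mb_{g,n})$ in $H^{4g-6+2n}(M^c_{g,n})$ is mapped isomorphically to $\Q$ by integration against $\lambda_g$. In particular, every $g$-dimensional subvariety of $M^c_{g,n}$ has a tautological cohomology class.
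\end{cor}

The main step is the following vanishing.

\begin{thm}\label{two}
Let $g\geq 2$ and $k\leq 2g$. A class in $H^k(\Mb_{g,n})$ which vanishes on every boundary divisor is zero. In particular, $H^{4g-6}(M_g)$ has no part of weight $4g-6$.
\end{thm}

The critical case is $n=0$, $k=2g$. Looijenga's theorem on the hyperelliptic locus shows that such a class $\xi$ is primitive. By the Hodge--Riemann relations, $\xi\overline{\xi}$ then has, up to sign, the positivity of a complete subvariety of $M_g$ of dimension $g-3$. We prove, using theta classes on the universal Jacobian, that an evaluation with this positivity must detect the trigonal locus. But the trigonal locus has no cohomology in which $\xi$ could survive. The argument occupies Sections 1--3.

The class $\lambda_g\lambda_{g-1}$ admits no such characterization.

\begin{thm}\label{three}
For every even $g\geq 12$, there is a nonzero tautological class in $H^{4g-4}(\Mb_g)$ which vanishes on every boundary divisor.
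\end{thm}

The class has codimension $2g-2$, one less than $\lambda_g\lambda_{g-1}$. It is constructed in Section 4 and is detected by the bielliptic locus.

All three theorems concern cohomology. We do not decide (A) or (B) in the Chow ring. For even $g\geq 12$, the least codimension of a nonzero tautological cohomology class vanishing on the boundary of $\Mb_g$ lies between $g+1$ and $2g-2$ by Theorems \ref{two} and \ref{three}. We do not determine it.

\section{\bf{Curves of low gonality}}

\subsection{Weights}\label{weights}
Let $\LL$ be a polarizable variation of Hodge structure of weight $w$ on $Y$. The weights of $H^k_c(Y,\LL)$ are at most $k+w$. Denote the quotient of weight $k+w$ by $P^k(Y,\LL)$, or by $P^k(Y)$ if $\LL=\Q$. We use three standard facts [D], [S].
\begin{enumerate}
\item[(i)] For $Z\subset Y$ closed, $P^k(Y\setminus Z)\rarr P^k(Y)\rarr P^k(Z)$ is exact.
\item[(ii)] If $U$ is open in a smooth proper $X$, then $P^k(U)$ injects into $H^k(X)$. If $X\setminus U$ is a normal crossings divisor with normalization $D$, the image is the kernel of $H^k(X)\rarr H^k(D)$. Dually, the kernel of $H^*(X)\rarr H^*(U)$ consists of the classes pushed forward from $D$.
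\item[(iii)] If $U$ is smooth, and open and dense in a projective $X$, then $P^k(U,\LL)$ injects into the intersection cohomology $IH^k(X,\LL)$. The latter satisfies hard Lefschetz and the Hodge--Riemann relations.
\end{enumerate}
These statements apply to our moduli stacks by passing to finite Galois covers and taking invariants.

\subsection{The hyperelliptic locus}
Let $g\geq 2$, and let $\pi:C^n\rarr M_g$ be the $n$-fold fiber power of the universal curve. Let $K_i$ be the relative canonical class of the $i^{th}$ factor, and let $\Delta_{ij}$ be the diagonals. Together with the $\kappa$ classes, they generate a subring $R^*(C^n)$ of the rational Chow ring $A^*(C^n)$.

Let $Z_n\subset C^n$ be the locus where the curve is hyperelliptic and all $n$ points equal one Weierstrass point. In particular, $Z_0\subset M_g$ is the hyperelliptic locus. Looijenga's theorem [L2] gives
\begin{equation}\label{looij}
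R^{g-2+n}(C^n)\subset \Q\cdot[Z_n].
\end{equation}
The stack $Z_n$ is smooth of dimension $2g-1$. Its coarse space is the quotient of $M_{0,2g+2}$ by $\mathbb{S}_{2g+2}$ or $\mathbb{S}_{2g+1}$, and has the rational cohomology of a point. Hence
\begin{equation}\label{hyp}
H^k_c(Z_n)=0\quad\text{for } k\neq 4g-2.
\end{equation}

\subsection{The trigonal locus}
Let $T\subset M_g$ be the closed locus of curves of gonality at most $3$.

\begin{lm}\label{trig}
For $g\geq 5$, $P^{2g}(T)=0$.
\end{lm}

\begin{proof}
By (\ref{hyp}) and (i), we may replace $T$ by $T\setminus Z_0$. The trigonal pencil is unique for $g\geq 5$, so we may further replace $T\setminus Z_0$ by the Hurwitz stack $\mathcal{H}$ of smooth triple covers of a line. This stack is smooth of dimension $2g+1$. By duality, we must show that the part of weight $2g+2$ in $H^{2g+2}(\mathcal{H})$ vanishes.

Stratify $\mathcal{H}$ by the Maroni invariant. Triple covers are given by binary cubic forms [Mi], so each stratum is, up to a finite gerbe, the quotient of an open subset of a representation by a connected linear algebraic group $G$. The pure cohomology of a stratum is therefore a quotient of $H^*(BG)$, and is spanned by algebraic cycles. By the dual of (i), the same holds for $\mathcal{H}$. Canning and Larson [CL, Theorem 1.1] have proven $A^i(\mathcal{H})=0$ for $i\geq 3$. We apply this with $i=g+1$.
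\end{proof}

\section{\bf{Positive evaluations}}

\subsection{Results}
Let $\phi:A^{g-3}(M_g)\rarr\mathbb{R}$ be a linear map. For $\alpha\in A^{g-3+n}(C^n)$, write $\phi(\alpha)$ for $\phi(\pi_*\alpha)$. Call $\phi$ {\em positive} if
$$\phi(L_1\cdots L_{g-3+n})>0$$
for all $n\geq 1$ and all ample classes $L_i\in R^1(C^n)$. Ampleness refers to the quasi-projective coarse space.

\begin{pr}\label{pos}
Let $g\geq 5$. A positive $\phi$ is nonzero on some cycle supported on $T$.
\end{pr}

\subsection{Theta classes}
Let $J\rarr M_g$ be the universal Jacobian, and let $\theta\in A^1(J)$ be the symmetric theta class which is trivial along the zero section. By [DM],
$$[N]^*\theta=N^2\theta,\qquad \theta^g=g!\,[0],\qquad \theta^{g+1}=0.$$
For integers $a=(a_1,\ldots,a_n)$ of sum zero, the pull-back of $\theta$ along $\mathcal{O}(\sum a_ip_i)$ is
$$\theta(a)=\frac12\sum_i a_i^2K_i-\sum_{i<j}a_ia_j\Delta_{ij}\ \in R^1(C^n),$$
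see [Ha], [GZ]. We use the same formula for rational $a$. The restriction of $\theta(a)$ to $\Delta_{ij}\cong C^{n-1}$ is obtained by replacing $a_i,a_j$ with their sum.

The identity $\theta(a)^{g+1}=0$ is polynomial in $a$. Differentiating it within the hyperplane $\sum a_i=0$, we find that the class
\begin{equation}\label{deriv}
\theta(a)^g\cdot\Big(a_iK_i-\sum_{l\neq i}a_l\Delta_{il}\Big)\quad\text{is independent of } i.
\end{equation}
This is a form of the formula of [BSSZ] for a cotangent line class on a double ramification cycle.

\begin{lm}\label{ample}
The class $K_1+\ldots+K_n$ is ample on $C^n$. The classes $K_i$ and $\theta(a)$ are limits of ample classes in $R^1(C^n)$.
\end{lm}

\begin{proof}
Since $\theta$ is relatively ample and $\kappa_1$ is ample on $M_g$, the class $\theta+c\kappa_1$ is ample on $J$ for all large $c$. Pulling back by the finite maps $[N]$, we see it is ample for every $c>0$. The map $C^1\rarr J$ given by $\mathcal{O}((2g-2)p)\otimes\omega^{-1}$ is finite and pulls $\theta+\kappa_1/2$ back to $2g(g-1)K_1$. So $K_1$ is ample on $C^1$. As $C^n\rarr (C^1)^n$ is quasi-finite, $\sum K_i$ is ample. Finally, $K_i$ and $\theta(a)+c\kappa_1$ for $c>0$ are semiample, so they become ample after adding any positive multiple of $\sum K_i$.
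\end{proof}

\begin{lm}\label{squeeze}
Let $\phi$ be positive and $n\geq 4$. Let $\beta$ be the product of $\theta(a)^g$ and $n-4$ ample classes in $R^1(C^n)$. Then $\phi(\beta K_i)\geq 0$. If equality holds for all $i$, then $\phi(\beta L)=0$ for all $L\in R^1(C^n)$.
\end{lm}

\begin{proof}
The inequality follows from Lemma \ref{ample} by continuity. For large $c$, both classes $c\sum K_i\pm L$ are ample. In the case of equality we obtain $\pm\phi(\beta L)\geq 0$.
\end{proof}

\subsection{A relation away from the trigonal locus}

\begin{lm}\label{compare}
Over $M_g\setminus T$, we have $\theta(1,2,-3)^g=\theta(1,1,-2)^g$ in the Chow ring.
\end{lm}

\begin{proof}
For $m=1,2$, let $Y_m\subset C^3$ be the scheme on which $\mathcal{O}(p+mq-(m+1)r)$ is fiberwise trivial. Over $M_g\setminus T$, the Abel map of degree $m+1$ is a closed embedding. Hence $Y_m$ is defined there by the equality of divisors $p+mq=(m+1)r$.

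Let $x,y$ be the values at $p,q$ of a local coordinate centered at $r$. The ideal of $Y_m$ is generated by the power sums $x^j+my^j$ for $1\leq j\leq m+1$, and so equals
$$I=(x+my,\ y^2).$$
Thus $Y_m$ is a local complete intersection of codimension $2$. Its cycle is twice the small diagonal $\delta$, whose ideal is $\mathfrak{m}=(x,y)$.

The conormal bundle of the zero section of $J$ is $\hodge$. Along $\delta$, it surjects onto the conormal bundle $I/\mathfrak{m}I$ of $Y_m$ by
$$\eta\ \mapsto\ \int_r^p\eta+m\int_r^q\eta.$$
If $\eta$ vanishes to order $2$ at $r$, the right side lies in $\mathfrak{m}^3\subset\mathfrak{m}I$. By comparing ranks, the kernel is the bundle $\mathbb{F}$ with fiber $H^0(\omega(-2r))$. The excess intersection formula now gives
$$\theta(1,m,-m-1)^g=2\,g!\ c_{g-2}(\mathbb{F}^*)\cap[\delta]$$
for both values of $m$.
\end{proof}

\subsection{Three points}
For the rest of Section 2, suppose $\phi$ is positive and vanishes on all cycles supported on $T$. For $a_1+a_2+a_3=0$, let
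$$F(a_1,a_2,a_3)=\phi\big(\theta(a_1,a_2,a_3)^g\big).$$
The polynomial $F$ is symmetric and homogeneous of degree $2g$. It is nonnegative by Lemma \ref{ample}. It vanishes when some $a_i=0$, as the integrand is then pulled back from $C^2$. Lemma \ref{compare} yields
\begin{equation}\label{equal}
F(1,2,-3)=F(1,1,-2).
\end{equation}

\begin{lm}\label{Fzero}
$F=0$.
\end{lm}

\begin{proof}
Let $f(s)=F(s,1-s,-1)$. For rational $s,t\in(0,1)$, take
$$a=(s,\,-t,\,1-s,\,t-1),\qquad k_i=\phi(\theta(a)^gK_i)\geq 0.$$
The comparison of $i=1$ and $i=2$ in (\ref{deriv}) reads
\begin{multline}\label{master}
(1-s)f(t)+(1-t)f(s)=sk_1+tk_2+(s+t)\,F(s-t,1-s,t-1)\\
+(1-s)\,F(1-s-t,s,t-1)+(1-t)\,F(s+t-1,-t,1-s).
\end{multline}
Every term is nonnegative.

First, let $s=1/3$ and $t=2/3$. The last two terms vanish, and by (\ref{equal}) the third term on the right equals the left side. Hence $k_1=k_2=0$. Reversing the order of the points sends $a$ to $-a$, so $k_3=k_4=0$ as well. By Lemma \ref{squeeze}, $\phi(\theta(a)^g\Delta_{12})=0$. Both sides of (\ref{equal}) therefore vanish, and $f(1/3)=0$.

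Let $\Sigma$ be the set of rational zeros of $f$ in $(0,1)$. It is stable under $s\mapsto 1-s$. If $s<t$ lie in $\Sigma$, then (\ref{master}) forces $F(s-t,1-s,t-1)=0$, which means $(1-t)/(1-s)\in\Sigma$. So $\Sigma$ contains $x/y$ whenever it contains $x<y$. If $1/N\in\Sigma$ with $N\geq 3$, then $\Sigma$ contains, in turn,
$$\frac{N-1}{N},\quad \frac1{N-1},\quad \frac{N-2}{N-1},\quad \frac{N(N-2)}{(N-1)^2},\quad \frac{1}{(N-1)^2}.$$
Since $(N-1)^2>N$ and $1/3\in\Sigma$, the polynomial $f$ has infinitely many zeros.
\end{proof}

\subsection{Proof of Proposition \ref{pos}}
We show by induction on $n\geq 3$ that
\begin{equation}\label{ind}
\phi\big(\theta(a)^g\,L_1\cdots L_{n-3}\big)=0
\end{equation}
for all $a$ and all $L_i\in R^1(C^n)$. The case $n=3$ is Lemma \ref{Fzero}.

Let $n\geq 4$. By polynomiality and multilinearity, we may assume that no $a_i$ is zero and that $L_1,\ldots,L_{n-4}$ are ample. Let $\beta=\theta(a)^gL_1\cdots L_{n-4}$. By induction, $\phi(\beta\Delta_{il})=0$ for all diagonals. Relation (\ref{deriv}) then says that $a_i\,\phi(\beta K_i)$ is independent of $i$. The $a_i$ take both signs, while $\phi(\beta K_i)\geq 0$. So all $\phi(\beta K_i)$ vanish, and Lemma \ref{squeeze} gives (\ref{ind}).

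Now take $n=g+1$ and $a=(1,\ldots,1,-g)$. By Jacobi inversion, $\theta(a)^g$ has degree $(g!)^2$ on the fibers of the last projection $C^{g+1}\rarr C^1$. Hence
$$0=\phi\big(\theta(a)^gK_{g+1}^{g-2}\big)=(g!)^2\,\phi(K_1^{g-2}),$$
where the last class is taken on $C^1$. Since $K_1$ is ample there, positivity is contradicted. \qed

\section{\bf{Theorems \ref{one} and \ref{two}}}

\subsection{Reduction}
Let $\V$ be the local system on $M_g$ given by the first cohomology of the curve.

\begin{pr}\label{pure}
For $g\geq 2$, the groups $P^{2g-1}(M_g)$, $P^{2g-1}(M_g,\V)$, and $P^{2g}(M_g)$ vanish.
\end{pr}

Theorem \ref{two} follows from Proposition \ref{pure}. By (ii), a class vanishing on the boundary comes from $H^k_c(M_{g,n})$. Harer's computation of the virtual cohomological dimension [Har] gives, for every local system $\LL$,
$$H^k_c(M_g,\LL)=0\ \ (k<2g-1),\qquad H^k_c(M_{g,n})=0\ \ (k<2g-2+n).$$
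The cases $n\geq 3$ are thus settled. For $n\leq 2$, we have $M_{g,n}\subset C^n\subset\Mb_{g,n}$, so it suffices to prove $P^k(C^n)=0$ for $k\leq 2g$. In this range, the only possibly nonzero terms of the Leray spectral sequence for $\pi$ are $H^{2g-1}_c(M_g)$, $H^{2g}_c(M_g)$, and copies of $H^{2g-1}_c(M_g,\V)$. The spectral sequence respects weights, so Proposition \ref{pure} applies. The last assertion of Theorem \ref{two} is the dual of $P^{2g}(M_g)=0$.

\subsection{Proof of Proposition \ref{pure}}
Let $\LL$ be $\Q$ or $\V$, and let $\xi\in H^{2g-1}_c(M_g,\LL)$. The restriction of $\xi$ to $Z_0$ is zero: use (\ref{hyp}) for $\Q$, and the action of the hyperelliptic involution by $-1$ for $\V$. By (\ref{looij}), $\kappa_1^{g-2}\xi=0$. The class $\kappa_1$ is ample on $\Mb_g$, and $(2g-1)+(g-2)=\dim M_g$. By hard Lefschetz, $\xi$ maps to zero in $IH^{2g-1}(\Mb_g,\LL)$. The first two groups therefore vanish by (iii).

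The third group is dual to the part of weight $4g-6$ in $H^{4g-6}(M_g)$. We have $H^2(M_2)=0$, the group $H^6(M_3)$ has weight $12$ by [L1], and $H^{10}(M_4)=0$ by [T]. So let $g\geq 5$.

Suppose $\xi\in H^{2g}_c(M_g,\com)$ has nonzero image in $P^{2g}(M_g)\otimes\com$, of Hodge type $(p,q)$. Define
$$\phi(\alpha)=(-1)^g\,i^{\,p-q}\int_{M_g}\xi\,\overline{\xi}\,\alpha,\qquad \alpha\in A^{g-3}(M_g).$$
By Lemma \ref{trig}, the restriction of $\xi\overline{\xi}$ to $T$ has weights below $4g$. So $\phi$ vanishes on cycles supported on $T$. We will contradict Proposition \ref{pos} by showing that $\phi$ is positive.

Let $d=g-3+n$, and let $L_0,\ldots,L_d\in R^1(C^n)$ be ample. By (\ref{looij}), their product is a multiple of $[Z_n]$. By (\ref{hyp}), $\xi$ restricts to zero on $Z_n$. Hence
\begin{equation}\label{prim}
\pi^*\xi\cdot L_0L_1\cdots L_d=0\quad\text{in } H^*_c(C^n,\com).
\end{equation}

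Let $U\rarr C^n$ be the cover defined by level $3$ structures. There is a smooth projective compactification $X$ of $U$ to which all the $L_i$ extend as ample classes. To find it, start with any smooth projective compactification and an ample divisor $A$. For suitable $m$, each $mL_i-A$ is globally generated on $U$. Resolve the associated rational maps by blowing up outside $U$. Then each $mL_i-A$ has a nef extension, and $A$ has an ample extension, obtained by subtracting a small exceptional divisor.

As $U\rarr M_g$ is smooth, projective, and surjective, pull-back is injective on $P^{2g}$. By (ii), the image $\xi_X\in H^{p,q}(X)$ of $\xi$ is nonzero. We have $\dim X=2g+d$, and $\xi_XL_0\cdots L_d=0$ by (\ref{prim}). Under exactly these conditions, the mixed Hodge--Riemann relations [DN], [Cat] assert
$$(-1)^g\,i^{\,p-q}\int_X\xi_X\,\overline{\xi}_X\,L_1\cdots L_d>0.$$
The left side is $\phi(L_1\cdots L_d)$ times the degree of $U\rarr C^n$. \qed

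\subsection{Proof of Theorem \ref{one}}
Let $I_{g,n}\subset H^*(\Mb_{g,n})$ be the kernel of $\iota^*$, and let $I_{0,n}=H^*(\Mb_{0,n})$. We prove by induction on $3g-3+n$ that the part of $I_{g,n}$ of degree at most $2g$ is $\Q\lambda_g$. The cases $g=0$ and $(g,n)=(1,1)$ are clear.

Let $\xi\in I_{g,n}$ have degree at most $2g$. The pull-back of $\xi$ to a separating divisor
$$D=\Mb_{g_1,n_1+1}\times\Mb_{g_2,n_2+1}$$
lies in $I_{g_1,n_1+1}\otimes I_{g_2,n_2+1}$ by the K\"unneth formula. By induction, it equals $c_D\,\lambda_{g_1}\otimes\lambda_{g_2}$, which is the pull-back of $c_D\lambda_g$.

The constant $c_D$ does not depend on $D$. For $(g,n)=(2,0)$ there is only one $D$. Otherwise, consider the map
$$(\Mb_{1,1})^g\times\Mb_{0,g+n}\rarr\Mb_{g,n}$$
which attaches $g$ elliptic tails. The integral of $\xi$ over $(\Mb_{1,1})^g\times\{z\}$ is independent of $z$. For a suitable $z$, this family factors through $D$, and the integral is $c_D/24^g$.

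After subtracting a multiple of $\lambda_g$, we may thus assume that $\xi$ vanishes on every boundary divisor. If $g\geq 2$, then $\xi=0$ by Theorem \ref{two}. If $g=1$ and $n\geq 2$, then $\xi=0$ since $H^k_c(M_{1,n})=0$ for $k\leq 2$. This is Harer's bound for $n\geq 3$, while $M_{1,2}$ has the cohomology of a point. \qed

\vspace{+10pt}
Corollary \ref{socle} is the dual statement. By (ii), the kernel of restriction to $M^c_{g,n}$ is the image of $\iota_*$, which is the orthogonal complement of the kernel of $\iota^*$. The family of elliptic tails above is a tautological cycle on which $\lambda_g$ is nonzero.

\section{\bf{Theorem \ref{three}}}

\subsection{Context}
Let $g\geq 12$ be even, $k=g-2$, and $n=2k$. Let
$$\mu:\Mb_{2,n}\rarr\Mb_g$$
glue $p_{2i-1}$ to $p_{2i}$ for $1\leq i\leq k$. The class of Theorem \ref{three} will be of the form $\mu_*e$.

Graber and Pandharipande [GP] used the cusp form of weight $12$ to show that a bielliptic cycle on $\Mb_{2,20}$ is not tautological, and van Zelm [vZ] transferred the result to $\Mb_{12}$. The role of the local system $\W$ below was discovered by Petersen and Tommasi [PT], [P2]. The idea of pushing a tautological class forward from $\Mb_{2,20}$ and pairing it with a bielliptic cycle is due to Canning [Ca], and for $g=12$ our class is essentially his. Explicit classes on $\Mb_{2,2k}$ of the same degree as $e$ are given in [CKP]. What must be supplied here is the vanishing on the whole boundary, together with the non-vanishing for every even $k\geq 10$.

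\subsection{A projection in genus 2}
Identify $M^c_2$ with the stack $A_2$ of principally polarized abelian surfaces. The local system $\V$ extends to $A_2$ and is self-dual. We omit Tate twists. Let $\Lambda\subset\bigwedge^2\V$ be the primitive part, an orthogonal local system of rank $5$, and let $\W$ be the harmonic part of $\sym^k\Lambda$. It is irreducible of highest weight $(k,k)$, so it does not occur in $\V^{\otimes s}$ for $s<n$. Grouping the factors in consecutive pairs defines a projection
$$\mathrm{pr}:\V^{\otimes n}\rarr\W.$$

On the universal abelian surface, there is a unique class in $H^1$ with coefficients in $\V$ which is the identity tensor on the fibers and vanishes on the zero section. Let $u_i\in H^1(M^c_{2,n},\V)$ be its pull-back along the section extending $\mathcal{O}(2p_i)\otimes\omega^{-1}$. Using the proper map $f:M^c_{2,n}\rarr A_2$, define
$$\rho:H^{n+2}(M^c_{2,n})\rarr H^2(A_2,\W),\qquad \rho(y)=\mathrm{pr}\,f_*(y\,u_1\cdots u_n).$$
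In this Section, $C^n$ denotes the fiber power in genus $2$. The same formula defines
$$\rho^\circ:H^{n+2}(C^n)\rarr H^2(M_2,\W).$$
The restriction of $\rho(y)$ to $M_2$ is the value of $\rho^\circ$ on the push-forward of $y$ to $C^n$.

\begin{lm}\label{kill}
If $L$ is one of the classes $K_i$, $\Delta_{ij}$, and $y\in H^n(C^n)$, then $\rho^\circ(Ly)=0$.
\end{lm}

\begin{proof}
By the Leray--Hirsch theorem with local coefficients, we may assume
$$y=\langle x,u_I\rangle\,K_{I'},\qquad x\in H^r(M_2,\V^{\otimes I}),\qquad r+|I|+2|I'|=n.$$
Here $u_I$ and $K_{I'}$ are products over disjoint sets of markings. Then $\rho^\circ(Ly)$ is obtained by contracting $x$ with
$$\tau=\pi_*(L\,K_{I'}\,u_I\,u_1\cdots u_n)\in H^{2-r}(M_2,\V^{\otimes I}\otimes\V^{\otimes n})$$
and projecting to $\W$. Odd tensor powers of $\V$ have no cohomology on $M_2$, because of the hyperelliptic involution. So we may assume $r=2$ or $r=0$.

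If $r=2$, then $\tau$ is a map of local systems with source $\V^{\otimes I}$, and $|I|<n$. Its projection to $\W$ vanishes.

Let $r=0$. The class $\tau$ is a tensor product of fiber integrals on the universal curve,
$$\pi_*(K^a u^{s})\in H^{2a+s-2}(M_2,\V^{\otimes s}).$$
If $\tau\neq 0$, all the $s$ are even. So one factor has degree $2$, and hence $s\leq 4$, while the others have degree $0$. Therefore $\rho^\circ(Ly)$ is the image of a class under a map $\V^{\otimes s}\rarr\W$ with $s\leq 4$. Such a map is zero.
\end{proof}

Every class on $\Delta_{ij}$ is restricted from $C^n$. So $\rho^\circ$ kills all classes pushed forward from $\Delta_{ij}$. Applying the hyperelliptic involution to $p_j$ only changes the sign of $u_j$. Hence $\rho^\circ$ also kills all classes pushed forward from the divisor $\Gamma_{ij}$ where $p_i$ and $p_j$ are hyperelliptic conjugates.

\subsection{The bielliptic class}
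Let $S$ parametrize principally polarized abelian surfaces with an involution $\sigma$ whose two eigen-subvarieties are elliptic curves of degree $2$. Such a surface is obtained by gluing two elliptic curves along their $2$-torsion. Thus $S$ is a smooth irreducible surface, and $\lambda_1=0$ on $S$. The map $h:S\rarr A_2$ is finite. Over $M_2$, the surface $S$ parametrizes curves with a bielliptic involution.

The action of $\sigma$ on $\V$ defines a non-isotropic section $v$ of $h^*\Lambda$. Let
$$b=h_*(\mathrm{pr}\,v^k)\in H^2(A_2,\W).$$
Let $B\subset C^n$ be the locus where $p_{2i}=\sigma(p_{2i-1})$ for a bielliptic involution $\sigma$ and all $i$. It is irreducible of codimension $k+1$. The integral of $u_{2i-1}u_{2i}$ over the graph of $\sigma$ is a nonzero multiple of $v$. Hence
\begin{equation}\label{bB}
\rho^\circ([B])=c\cdot b|_{M_2},\qquad c\neq 0.
\end{equation}

\begin{lm}\label{notinner}
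The class $b|_{M_2}$ is not in the image of $H^2_c(A_2,\W)\rarr H^2(M_2,\W)$.
\end{lm}

\begin{proof}
Let $j:A_1\times A_1\rarr A_2$ be the product map, whose image is $A_2\setminus M_2$. If the Lemma fails, there is a class $w\in H^0(A_1\times A_1,\W)$ such that $b-j_*w$ is the image of some $z\in H^2_c(A_2,\W)$. Since $\lambda_1$ vanishes on both $S$ and $A_1\times A_1$,
\begin{equation}\label{orth}
\int_{A_2}\langle z,x\rangle\,\lambda_1=0\quad\text{for all } x\in H^2_c(A_2,\W).
\end{equation}

Consider the intersection cohomology of $\W$ on the Satake compactification, where $\lambda_1$ is ample. The group $IH^6$ is dual to $IH^0=0$, so all of $IH^2$ is primitive. The form in (\ref{orth}) therefore polarizes $IH^2$, and is nondegenerate on the Hodge substructure $P^2(A_2,\W)$. So $z$ maps to zero in $IH^2$, and $b=j_*w$. The normal bundle of $j$ is torsion, so $j^*b=0$.

On the other hand, we can compute $j^*b$. On a polarized product of two elliptic curves, an involution of the type parametrized by $S$ must exchange the factors. The reduced fiber product of $h$ and $j$ is thus the diagonal $\delta:A_1\rarr A_1\times A_1$, which has the expected dimension. So $j^*b$ is a positive multiple of $\delta_*(\mathrm{pr}\,v^k)$.

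Write $j^*\V=\V_1\oplus\V_2$. Then $j^*\Lambda=\Q\oplus(\V_1\otimes\V_2)$, with coordinates $(x_0,x)$, and $v$ lies in the second summand. View $\mathrm{pr}\,v^k$ as evaluation at $v$ on harmonic polynomials of degree $k$. The harmonic polynomials $q(x)$ of degree $10$ form the local system $\sym^{10}\V_1\otimes\sym^{10}\V_2$. As $k-10$ is even and nonnegative, $q(x)\,|x|^{k-10}$ is a polynomial. It has a unique harmonic extension which is even in $x_0$. The extension is equivariant and takes the value $q(v)\,|v|^{k-10}$ at $v$. Dually, we obtain a map
$$j^*\W\rarr\sym^{10}\V_1\otimes\sym^{10}\V_2$$
sending $\mathrm{pr}\,v^k$ to a nonzero multiple of the invariant tensor on the diagonal.

The image of $j^*b$ under this map represents a nonzero multiple of the cup product pairing on $H^1_c(A_1,\sym^{10}\V_1)$. This pairing is nonzero by the Eichler--Shimura isomorphism, since there is a cusp form of weight $12$. So $j^*b\neq 0$, a contradiction.
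\end{proof}

\subsection{Proof of Theorem \ref{three}}
By Lemma \ref{notinner}, there is a linear form $\ell$ on $H^2(M_2,\W)$ which kills the image of $H^2_c(A_2,\W)$ and is nonzero on $b$. Define $e\in H^{n+4}(\Mb_{2,n})$ by Poincar\'e duality:
$$\int_{\Mb_{2,n}}e\cdot y=\ell\big(\rho(y)|_{M_2}\big),\qquad y\in H^{n+2}(\Mb_{2,n}).$$
The class $\mu_*e$ has degree $n+4+2k=4g-4$. We verify the three required properties.

\vspace{+6pt}
\noindent{\em The class is tautological.} The map $\rho$ preserves compact supports. So $e$ pairs to zero with $H^{n+2}_c(M^c_{2,n})$, and hence restricts to zero on $M^c_{2,n}$. By (ii), $e$ is pushed forward from $H^{n+2}(\Mb_{1,n+2})$. Petersen [P1] has proven that the even cohomology of $\Mb_{1,n+2}$ is spanned by classes of boundary strata. So $e$ and $\mu_*e$ are tautological.

\vspace{+6pt}
\noindent{\em The class vanishes on the boundary.} A boundary divisor of $\Mb_{2,n}$ either lies over the boundary of $\Mb_2$, or maps into a diagonal of $C^n$ over $M_2$. By Lemma \ref{kill}, $e$ pairs to zero with all classes pushed forward from it. So $e$ vanishes on every boundary divisor. Over $M_2$, the cotangent line class $\psi_i$ differs from $K_i$ by boundary divisors. Lemma \ref{kill} therefore also gives $\psi_ie=0$.

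By the excess intersection formula for strata [GP, Appendix A], the pull-back of $\mu_*e$ to a boundary divisor of $\Mb_g$ is a sum of push-forwards of two kinds of classes: restrictions of $e$ to boundary divisors of $\Mb_{2,n}$, and the classes $-(\psi_{2i-1}+\psi_{2i})\,e$. All of these are zero.

\vspace{+6pt}
\noindent{\em The class is nonzero.} Let $\overline{B}_g\subset\Mb_g$ be the closure of the bielliptic locus, of codimension $g-1=k+1$. A point of $M_{2,n}\cap\mu^{-1}(\overline{B}_g)$ gives an irreducible $k$-nodal curve with an involution whose quotient has arithmetic genus $1$. A node whose two branches are exchanged maps to a smooth point of the quotient. Every other orbit of nodes contributes a node to the quotient.

If the involution of the normalization is bielliptic, all the nodes must be of the first kind, and the point lies in $B$. If it is hyperelliptic, all but at most two nodes are of the first kind, and the point lies in some $\Gamma_{2i-1,2i}$. Conversely, $B\cap M_{2,n}$ lies in $\mu^{-1}(\overline{B}_g)$: insert a rational bridge with two fixed points at each node, and smooth the resulting admissible double cover.

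Since $B$ has the expected codimension and lies in no $\Gamma_{2i-1,2i}$, it occurs with positive multiplicity in $\mu^*[\overline{B}_g]$. The rest of this cycle is supported on the boundary and on the divisors $\Gamma_{2i-1,2i}$, and pairs to zero with $e$. By (\ref{bB}),
$$\int_{\Mb_g}\mu_*e\cdot[\overline{B}_g]$$
is a nonzero multiple of $\ell(b)\neq 0$. \qed

\begin{thebibliography}{[BSSZ]}

\bibitem[AC]{AC} E. Arbarello and M. Cornalba, {\em Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES {\bf 88} (1998), 97--127.

\bibitem[BFP]{BFP} J. Bergstr\"om, C. Faber, and S. Payne, {\em Polynomial point counts and odd cohomology vanishing on moduli spaces of stable curves}, Ann. of Math. {\bf 199} (2024).

\bibitem[BSSZ]{BSSZ} A. Buryak, S. Shadrin, L. Spitz, and D. Zvonkine, {\em Integrals of $\psi$-classes over double ramification cycles}, Amer. J. Math. {\bf 137} (2015).

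\bibitem[Ca]{Ca} S. Canning, {\em The tautological ring of $\overline{\mathcal{M}}_{g,n}$ is rarely Gorenstein}, preprint 2024.

\bibitem[CKP]{CKP} S. Canning, B. Kong, R. Pandharipande, D. Petersen, A. Pixton, and J. Schmitt, {\em A new tautological relation on $\overline{\mathcal{M}}_{2,14}$ in cohomology}, {\tt arXiv:2611.17536}.

\bibitem[CL]{CL} S. Canning and H. Larson, {\em Chow rings of low-degree Hurwitz spaces}, J. Reine Angew. Math. {\bf 789} (2022).

\bibitem[CLS]{CLS} S. Canning, H. Larson, and J. Schmitt, {\em The Gorenstein property and Pixton's conjecture for compact type moduli}, {\tt arXiv:2607.02249}.

\bibitem[Cat]{Cat} E. Cattani, {\em Mixed Lefschetz theorems and Hodge--Riemann bilinear relations}, Int. Math. Res. Not. (2008).

\bibitem[CGP]{CGP} M. Chan, S. Galatius, and S. Payne, {\em Tropical curves, graph complexes, and top weight cohomology of $\mathcal{M}_g$}, J. Amer. Math. Soc. {\bf 34} (2021).

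\bibitem[CFP]{CFP} T. Church, B. Farb, and A. Putman, {\em The rational cohomology of the mapping class group vanishes in its virtual cohomological dimension}, Int. Math. Res. Not. (2012).

\bibitem[D]{D} P. Deligne, {\em Th\'eorie de Hodge III}, Publ. Math. IH\'ES {\bf 44} (1974).

\bibitem[DM]{DM} C. Deninger and J. Murre, {\em Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. {\bf 422} (1991).

\bibitem[DN]{DN} T.-C. Dinh and V.-A. Nguy\^en, {\em The mixed Hodge--Riemann bilinear relations for compact K\"ahler manifolds}, Geom. Funct. Anal. {\bf 16} (2006).

\bibitem[F]{F} C. Faber, {\em A remark on a conjecture of Hain and Looijenga}, {\tt arXiv:0812.3631}.

\bibitem[FP1]{FP1} C. Faber and R. Pandharipande, {\em Logarithmic series and Hodge integrals in the tautological ring} (with an appendix by D. Zagier), Michigan Math. J. {\bf 48} (2000).

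\bibitem[FP2]{FP2} C. Faber and R. Pandharipande, {\em Relative maps and tautological classes}, J. Eur. Math. Soc. {\bf 7} (2005).

\bibitem[GP]{GP} T. Graber and R. Pandharipande, {\em Constructions of nontautological classes on moduli spaces of curves}, Michigan Math. J. {\bf 51} (2003).

\bibitem[GV]{GV} T. Graber and R. Vakil, {\em Relative virtual localization and vanishing of tautological classes on moduli spaces of curves}, Duke Math. J. {\bf 130} (2005).

\bibitem[GZ]{GZ} S. Grushevsky and D. Zakharov, {\em The double ramification cycle and the theta divisor}, Proc. Amer. Math. Soc. {\bf 142} (2014).

\bibitem[Ha]{Ha} R. Hain, {\em Normal functions and the geometry of moduli spaces of curves}, in Handbook of Moduli, Vol. I, International Press, 2013.

\bibitem[HL]{HL} R. Hain and E. Looijenga, {\em Mapping class groups and moduli spaces of curves}, Proc. Sympos. Pure Math. {\bf 62}, Part 2 (1997), 97--142.

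\bibitem[Har]{Har} J. Harer, {\em The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. {\bf 84} (1986).

\bibitem[L1]{L1} E. Looijenga, {\em Cohomology of $\mathcal{M}_3$ and $\mathcal{M}_3^1$}, Contemp. Math. {\bf 150} (1993).

\bibitem[L2]{L2} E. Looijenga, {\em On the tautological ring of $\mathcal{M}_g$}, Invent. Math. {\bf 121} (1995), 411--419.

\bibitem[Mi]{Mi} R. Miranda, {\em Triple covers in algebraic geometry}, Amer. J. Math. {\bf 107} (1985).

\bibitem[MSS]{MSS} S. Morita, T. Sakasai, and M. Suzuki, {\em Abelianizations of derivation Lie algebras of the free associative algebra and the free Lie algebra}, Duke Math. J. {\bf 162} (2013).

\bibitem[P1]{P1} D. Petersen, {\em The structure of the tautological ring in genus one}, Duke Math. J. {\bf 163} (2014).

\bibitem[P2]{P2} D. Petersen, {\em Tautological rings of spaces of pointed genus two curves of compact type}, Compos. Math. {\bf 152} (2016).

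\bibitem[PT]{PT} D. Petersen and O. Tommasi, {\em The Gorenstein conjecture fails for the tautological ring of $\overline{\mathcal{M}}_{2,n}$}, Invent. Math. {\bf 196} (2014).

\bibitem[Pi]{Pi} A. Pixton, {\em The tautological ring of $\mathcal{M}_{25}$ is not Gorenstein}, {\tt arXiv:2609.15949}.

\bibitem[S]{S} M. Saito, {\em Modules de Hodge polarisables}, Publ. RIMS {\bf 24} (1988); {\em Mixed Hodge modules}, Publ. RIMS {\bf 26} (1990).

\bibitem[T]{T} O. Tommasi, {\em Rational cohomology of the moduli space of genus 4 curves}, Compos. Math. {\bf 141} (2005).

\bibitem[vZ]{vZ} J. van Zelm, {\em Nontautological bielliptic cycles}, Pacific J. Math. {\bf 294} (2018).

\end{thebibliography}
\end{document}
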